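\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{enumitem}
\usepackage[margin=1.0in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{examples}[thm]{Examples}
\numberwithin{equation}{section}

\newcommand{\G}{\mathbb{G}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\h}[1]{\widehat{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\nphi}{\mathfrak{n}_\varphi}
\newcommand{\npsi}{\mathfrak{n}_\psi}
\newcommand{\mphi}{\mathfrak{m}_\varphi^+}
\newcommand{\vphi}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\lm}{\lambda}
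\newcommand{\Lm}{\Lambda}
\newcommand{\Gam}{\Gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\ten}{\otimes}
\newcommand{\oten}{\overline{\otimes}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title[Herz restriction for quantum groups]{Herz restriction and closed subgroups of locally compact quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed quantum subgroup in the sense of Woronowicz is closed in the sense of Vaes, settling a problem left open by Daws--Kasprzak--Skalski--So\l tan \cite{DKSS}. Equivalently, the Herz restriction theorem holds for all locally compact quantum groups. This is deduced from a dichotomy for an arbitrary homomorphism from $\Hb$ to $\G$: the pull-back of the Fourier algebra $A(\G)$ is either contained in $A(\Hb)$, or contains no non-zero element of $C_0(\Hb)$. The proof loosely resembles the averaging technique of \cite{C}, with an order inequality in place of inner amenability. As applications, amenability and inner amenability pass to closed quantum subgroups in the sense of Woronowicz, and the translation action of such a subgroup is always integrable.
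\end{abstract}

\maketitle

\section{Introduction}

The restriction theorem of Herz \cite{Herz} is a basic tool of non-commutative harmonic analysis. For a closed subgroup $H$ of a locally compact group $G$, it asserts that restriction of functions maps the Fourier algebra $A(G)$ onto $A(H)$. Dually, $VN(H)$ embeds canonically into $VN(G)$. A topological hypothesis, the surjectivity of $C_0(G)\rightarrow C_0(H)$, thus has a measure theoretic consequence, and many hereditary properties of groups and their operator algebras rest on this fact.

For locally compact quantum groups, the hypothesis and the conclusion of Herz's theorem have become two competing definitions. Given a homomorphism from $\Hb$ to $\G$, one calls $\Hb$ a closed quantum subgroup \emph{in the sense of Woronowicz} if the associated morphism of universal $C^*$-algebras maps $C_u(\G)$ onto $C_u(\Hb)$, and \emph{in the sense of Vaes} \cite{V} if the dual morphism induces a normal embedding $L^\infty(\h{\Hb})\hookrightarrow L^\infty(\h{\G})$. The first condition is the direct translation of the classical definition. The second is the one used in the imprimitivity theorem \cite{V} and in the hereditary results of \cite{Cher,C}.

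The two notions were compared by Daws, Kasprzak, Skalski and So\l tan \cite{DKSS}. They showed that the second implies the first, identified the converse with a quantum version of Herz's theorem, and proved the converse for classical groups, for duals of classical groups, for compact $\Hb$, and for discrete $\G$. Daws \cite{D} later showed that the largest classical subgroup of any $\G$ is closed in the sense of Vaes. Kasprzak, Khosravi and So\l tan \cite{KKS} proved the converse under the additional assumption that the action of $\Hb$ on $L^\infty(\G)$ is integrable. To our knowledge, the general problem has remained open. The obstacle is that the usual classical argument uses the compactly supported functions in $A(G)$, for which no substitute is available in general. One knows only that restrictions of elements of $A(\G)$ are coefficients of a representation of $\Hb$ which vanish at infinity, and already for $\Hb=\Z$ there are such coefficients outside the Fourier algebra.

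In this paper we show that the two notions always coincide (Theorem \ref{t:closed}). No regularity, amenability, unimodularity or separability is assumed. In fact, for an arbitrary homomorphism from $\Hb$ to $\G$, as soon as one element of $A(\G)$ pulls back to a non-zero element of $C_0(\Hb)$, all of $A(\G)$ pulls back into $A(\Hb)$ (Theorem \ref{t:proper}).

Our argument may be compared with Crann's analysis of Haagerup's averaging technique \cite[\S4]{C}. There, the co-multiplication is inverted on one side by means of the fundamental unitary, an approximation is inserted in one tensor leg, and an ideal property forces the result to be integrable. Inner amenability serves to make the one-sided inverse a module map. Our proof has three loosely analogous steps, but we have no invariant state at our disposal, and we ask only for an inequality. For unit vectors $\alpha,\beta\in L^2(\G)$, the slice $a=(\om_{\alpha,\beta}\ten\id)(\h{W})$ satisfies
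\begin{equation}\label{e:intro}\om_{a\xi}\leq\om_\alpha\star\om_\xi, \ \ \ \xi\in L^2(\G),\end{equation}
in $L^1(\h{\G})$. On a spectral subspace where $a$ is invertible, (\ref{e:intro}) plays the role of the one-sided inverse. We approximate the pull-back of $\om_\alpha$ by a square integrable element. The error term is a small multiple of the quantity being estimated, and can be absorbed.

To exploit (\ref{e:intro}) we need seminorms which respect the order of $L^1(\h{\G})$ and on which $L^\infty(\Hb)$ acts boundedly. They are constructed in section 3 from functionals which are both positive and positive definite. Section 4 contains the averaging argument, and in section 5 we deduce the main theorems and their applications.

\section{Preliminaries}

\subsection{Weights} Inner products are linear in the first variable, $\om_{\xi,\eta}=\la\,\cdot\,\xi,\eta\ra$, and $\om_\xi=\om_{\xi,\xi}$. For a functional $\om$ we put $\overline{\om}(x)=\overline{\om(x^*)}$. We will smear with the Gaussians $g_n(z)=\sqrt{n/\pi}\,e^{-nz^2}$, $n\in\N$.

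Let $(\tau_t)$ be a weak* continuous one-parameter automorphism group of a von Neumann algebra $M$. For $z\in\C$, the domain $\mc{D}(\tau_z)$ consists of those $x$ for which $t\mapsto\tau_t(x)$ has a bounded weak* continuous extension to the closed horizontal strip between $\R$ and $z$, analytic in the interior. The map $\tau_z$ is multiplicative and injective, with inverse $\tau_{-z}$, and $\tau_z(x)^*=\tau_{\overline{z}}(x^*)$.

Let $\vphi$ be a normal semi-finite faithful weight on $M$, with GNS map $\Lm$, modular conjugation $J$, modular operator $\nabla$ and modular group $\sigma$. We write $\nphi=\{x\mid\vphi(x^*x)<\infty\}$ and $\mphi=\{x\geq0\mid\vphi(x)<\infty\}$. The following facts are standard (see \cite[Chapters VII, VIII]{T2} and \cite[\S1]{KV1}).
\begin{enumerate}[label=(W\arabic*)]
\item If a bounded net $(x_i)$ in $\nphi$ converges weak* to $x$ and $\sup_i\norm{\Lm(x_i)}<\infty$, then $x\in\nphi$.
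\item If $k\in\nphi$ and $v\in\mc{D}(\sigma_{i/2})$, then $kv\in\nphi$ and $\norm{\Lm(kv)}\leq\norm{\sigma_{i/2}(v)}\norm{\Lm(k)}$.
\item If $\vphi\circ\tau_t=c^t\vphi$ for some $c>0$, then the normal map $x\mapsto\int g_n(t)\tau_t(x)\,dt$ preserves $\mphi$ and $\nphi$.
\item $xJ\Lm(y)=JyJ\Lm(x)$ for $x,y\in\nphi$.
\end{enumerate}
For $z\in\mphi$ let $f_z:=\om_{J\Lm(z^{1/2})}\in M_*^+$. By (W4),
\begin{equation}\label{e:fz}f_z(1)=\vphi(z), \ \ \ \ f_z\leq\norm{z}\vphi, \ \ \ \ f_z(x)=\la\Lm(x),J\Lm(z)\ra, \ \ x\in\nphi.\end{equation}
The last formula shows that $z\mapsto f_z$ is additive and positively homogeneous.

\subsection{Locally Compact Quantum Groups} We use the conventions of \cite{KV1,KV2}. A locally compact quantum group $\G$ consists of a von Neumann algebra $L^\infty(\G)$, a co-multiplication $\Gam$, and left and right Haar weights $\vphi$ and $\psi$. The predual $L^1(\G)$ is a Banach algebra under $f\star g=(f\ten g)\circ\Gam$, and acts on $L^\infty(\G)$ by $f\star x=(\id\ten f)\Gam(x)$ and $x\star f=(f\ten\id)\Gam(x)$. Invariance of the Haar weights reads
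$$\vphi(x\star f)=f(1)\vphi(x), \ \ \ \ \psi(f\star x)=f(1)\psi(x),$$
for positive $f$ and positive $x$ of finite weight. The algebras $L^\infty(\G)$ and $L^\infty(\h{\G})$ act standardly on $L^2(\G)$, so their normal (positive) functionals are (positive) vector functionals.

The left fundamental unitary $W\in L^\infty(\G)\oten L^\infty(\h{\G})$ is determined by
\begin{equation}\label{e:W}(f\ten\id)(W^*)\Lm(x)=\Lm(x\star f), \ \ \ f\in L^1(\G), \ x\in\nphi,\end{equation}
and $\Gam(x)=W^*(1\ten x)W$. The fundamental unitary $\h{W}$ of $\h{\G}$ is the flip of $W^*$. The map
$$\hat{\lm}(\om)=(\om\ten\id)(\h{W})=(\id\ten\om)(W^*), \ \ \ \om\in L^1(\h{\G}),$$
is an injective homomorphism, whose range is the \emph{Fourier algebra} $A(\G)$. The norm closure of $A(\G)$ is the $C^*$-algebra $C_0(\G)$, which is weak* dense in $L^\infty(\G)$, and $A(\G)$ contains a dense $*$-subalgebra of $C_0(\G)$. Both $A(\G)$ and $C_0(\G)$ are $L^1(\G)$-sub-bimodules of $L^\infty(\G)$. Only scalars satisfy $\Gam(x)=1\ten x$, and $L^\infty(\G)'\cap L^\infty(\h{\G})=\C1$.

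The antipode has polar decomposition $S=R\circ\tau_{-i/2}$, where the unitary antipode $R$ commutes with the scaling group $\tau$. We take $\psi=\vphi\circ R$, and denote the modular groups of $\vphi$ and $\psi$ by $\sigma$ and $\sigma'$. By \cite[Proposition 6.8]{KV1}, the groups $\sigma$, $\sigma'$ and $\tau$ commute with one another, and
\begin{equation}\label{e:comm}
\Gam\sigma_t=(\tau_t\ten\sigma_t)\Gam, \ \ \ \ \Gam\tau_t=(\tau_t\ten\tau_t)\Gam=(\sigma_t\ten\sigma'_{-t})\Gam.
\end{equation}
Moreover, there is a constant $\nu>0$ such that
\begin{equation}\label{e:scale}
\vphi\circ\tau_t=\nu^{-t}\vphi, \ \ \ \psi\circ\tau_t=\nu^{-t}\psi, \ \ \ \vphi\circ\sigma'_t=\nu^t\vphi, \ \ \ \psi\circ\sigma_t=\nu^{-t}\psi.
\end{equation}
The scaling group of $\h{\G}$ has the form $\hat{\tau}_t(x)=P^{it}xP^{-it}$ for a positive non-singular operator $P$ on $L^2(\G)$.

The Haar weights are densely defined on $C_0(\G)$, where $\sigma$ is point-norm continuous. Hence
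\begin{equation}\label{e:dense}\nphi\cap\npsi\cap C_0(\G)\ \textnormal{ is norm dense in }\ C_0(\G).\end{equation}
Indeed, if $x\in\nphi\cap C_0(\G)$ and $y\in\npsi\cap C_0(\G)$, then $x\int g_n(t)\sigma_t(y)\,dt$ belongs to $\nphi$ by (W2), belongs to $\npsi$ by (W3), and converges to $xy$.

We write $C_u(\G)$ for the universal $C^*$-algebra of $\G$, $\pi_{\G}:C_u(\G)\rightarrow C_0(\G)$ for the reducing map, and $\WW_{\G}\in M(C_u(\G)\ten_{\min}C_u(\h{\G}))$ for the universal lift of $W$ \cite{K}. Through $\pi_{\G}$, the algebra $L^1(\G)$ is isometrically a closed two-sided ideal of $C_u(\G)^*$ \cite[Proposition 8.3]{K}. The slices of $\WW_{\G}$ by $L^1(\h{\G})$ are dense in $C_u(\G)$, and its slices by $L^1(\G)$ are dense in $C_u(\h{\G})$. The formula $\hat{\lm}(\mu)=(\pi_{\G}\ten\mu)(\WW_{\G}^*)$ extends $\hat{\lm}$ to an injective homomorphism $C_u(\h{\G})^*\rightarrow M(C_0(\G))$.

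\subsection{Homomorphisms} A \emph{homomorphism from $\Hb$ to $\G$} is a non-degenerate $*$-homomorphism $\Pi:C_u(\G)\rightarrow M(C_u(\Hb))$ intertwining the co-multiplications \cite[\S12]{K}, \cite{MRW}. It has a dual $\h{\Pi}:C_u(\h{\Hb})\rightarrow M(C_u(\h{\G}))$, determined by
\begin{equation}\label{e:dual}(\Pi\ten\id)(\WW_{\G})=(\id\ten\h{\Pi})(\WW_{\Hb}).\end{equation}
Put $\rho:=\pi_{\h{\G}}\circ\h{\Pi}:C_u(\h{\Hb})\rightarrow L^\infty(\h{\G})$. We call the homomorphism \emph{proper} if $\Pi(C_u(\G))\subseteq C_u(\Hb)$. Following \cite[\S3]{DKSS}, it identifies $\Hb$ with a \emph{closed quantum subgroup} of $\G$
\begin{itemize}
\item \emph{in the sense of Woronowicz} if $\Pi(C_u(\G))=C_u(\Hb)$;
\item \emph{in the sense of Vaes} if $\rho=\gamma\circ\pi_{\h{\Hb}}$ for an injective normal unital $*$-homomorphism $\gamma:L^\infty(\h{\Hb})\rightarrow L^\infty(\h{\G})$.
\end{itemize}
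Any normal $*$-homomorphism $\gamma$ with $\rho=\gamma\circ\pi_{\h{\Hb}}$ intertwines the co-multiplications, since $\h{\Pi}$ does.

For the rest of the paper we fix a homomorphism from $\Hb$ to $\G$. The symbols $\Gam$, $\vphi$, $\psi$, $\Lm$, $J$, $\nabla$, $\sigma$, $\sigma'$, $\tau$, $R$ and $S$ will refer to $\Hb$. Unless they carry a subscript, $\h{\Gam}$, $\h{W}$, $\h{R}$, $\hat{\tau}$ and $\hat{\lm}$ refer to $\h{\G}$. Vector functionals of vectors in $L^2(\G)$ are regarded as elements of $L^1(\h{\G})$.

The unitary $U:=(\pi_{\Hb}\ten\rho)(\WW_{\Hb})\in L^\infty(\Hb)\oten L^\infty(\h{\G})$ is the \emph{bicharacter} of the homomorphism. It satisfies
\begin{equation}\label{e:bichar}(\Gam\ten\id)(U)=U_{13}U_{23}, \ \ \ \ (\id\ten\h{\Gam})(U)=U_{13}U_{12},\end{equation}
as well as (see \cite[\S3]{MRW})
\begin{equation}\label{e:Rtau}(R\ten\h{R})(U)=U, \ \ \ \ (\tau_t\ten\hat{\tau}_t)(U)=U, \ \ \ t\in\R.\end{equation}
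Define the \emph{restriction map} $r:L^1(\h{\G})\rightarrow M(C_0(\Hb))$ and its range $\A$ by
\begin{equation}\label{e:r}r(\om):=(\id\ten\om)(U^*)=\hat{\lm}_{\Hb}(\om\circ\rho), \ \ \ \ \A:=r(L^1(\h{\G})).\end{equation}
Then $r$ is a contractive homomorphism, and by (\ref{e:dual}) the space $\A$ is norm dense in $\pi_{\Hb}(\Pi(C_u(\G)))$. As $\rho$ is non-degenerate, $r(\om)\neq0$ for every state $\om$. For a closed subgroup $H$ of a locally compact group $G$ we have $\A=A(G)|_H$.

Finally, like any unitary co-representation of $\Hb$, the bicharacter satisfies $(\id\ten\om)(U)\in\mc{D}(S)$ and $S((\id\ten\om)(U))=(\id\ten\om)(U^*)$ \cite[Theorem 1.6]{Wo}. Together with (\ref{e:Rtau}), this gives $\A\subseteq\mc{D}(\tau_{i/2})$ and
\begin{equation}\label{e:rrel}R(r(\om))=r(\om\circ\h{R}), \ \ \ \ \tau_t(r(\om))=r(\om\circ\hat{\tau}_{-t}), \ \ \ \ \tau_{i/2}(r(\om))=r(\overline{\om}\circ\h{R})^*.\end{equation}

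\section{Doubly Positive Functionals}

On a group, the positive definite functions are closed under products and complex conjugation. When the scaling group is non-trivial, the cone $r(L^1(\h{\G})^+)$ need not be closed under adjoints. This is repaired by moving to the middle of the strip of analyticity, as in the KMS-symmetric implementation of convolution operators \cite{SV}. We therefore put
$$\F(\om):=\tau_{i/4}(r(\om)), \ \ \ \om\in L^1(\h{\G}).$$

\begin{prop}\label{p:F} The map $\F:L^1(\h{\G})\rightarrow L^\infty(\Hb)$ is a contractive homomorphism with the same kernel as $r$. For $\om\in L^1(\h{\G})$ the following hold.
\begin{enumerate}[label=(\roman*)]
\item $\F(\om)^*=\F(\overline{\om}\circ\h{R})$.
\item The elements $\int g_n(t)\tau_t(\F(\om))\,dt$ belong to $\A$, and converge to $\F(\om)$ in norm.
\item If $\om$ is a state and $f\in L^1(\Hb)^+$, then $|f(\F(\om))|^2\leq((f\circ R)\star f)(\F(\om))$.
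\end{enumerate}
\end{prop}

\begin{proof} By (\ref{e:rrel}) and the three lines theorem, $\norm{\tau_z(r(\om))}\leq\norm{\om}$ for $0\leq\mathrm{Im}\,z\leq1/2$. Since $\tau_{i/4}$ is multiplicative and injective, the first assertion follows.

$(i)$ By (\ref{e:rrel}), $\F(\om)=\tau_{-i/4}(r(\overline{\om}\circ\h{R})^*)=\F(\overline{\om}\circ\h{R})^*$.

$(ii)$ The function $t\mapsto\tau_t(\F(\om))=\F(\om\circ\hat{\tau}_{-t})$ is norm continuous, which gives the convergence. Shifting the contour of integration,
$$\int g_n(t)\tau_t(\F(\om))\,dt=\int g_n(t-i/4)\tau_t(r(\om))\,dt=r\bigg(\int g_n(t-i/4)\,\om\circ\hat{\tau}_{-t}\,dt\bigg)\in\A.$$

$(iii)$ For $f\in L^1(\Hb)$ and $0\leq\mathrm{Im}\,z\leq1/2$ define $T_z(f)\in L^\infty(\h{\G})$ by
$$\om'(T_z(f))=f(\tau_z(r(\om'))), \ \ \ \om'\in L^1(\h{\G}).$$
The function $z\mapsto T_z(f)$ is bounded, weak* continuous, and analytic in the open strip. We have $T_0(f)=(f\ten\id)(U^*)$, and $T_t(f)=\hat{\tau}_{-t}(T_0(f))$ for real $t$. Thus $T(f):=T_{i/4}(f)$ equals $\hat{\tau}_{-i/4}(T_0(f))$. By (\ref{e:bichar}) the map $T_0$ reverses products, and hence so does $T$. Also, by $(i)$ and (\ref{e:rrel}),
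$$\om'(T(f)^*)=\overline{f}(\F(\overline{\om'})^*)=\overline{f}(\F(\om'\circ\h{R}))=\overline{f}(R(\F(\om'))),$$
so $T(f)^*=T(\overline{f}\circ R)$. For positive $f$ we obtain $T((f\circ R)\star f)=T(f)T(f)^*$, and $(iii)$ is the Cauchy--Schwarz inequality $|\om(T(f))|^2\leq\om(T(f)T(f)^*)$.
\end{proof}

\begin{defn} A functional $\mu\in L^1(\Hb)^+$ is \emph{doubly positive} if $\mu(\F(\om))\geq0$ for all $\om\in L^1(\h{\G})^+$. We let $\mc{P}$ denote the set of doubly positive $\mu$ satisfying $\mu\leq\vphi+\psi$ on $L^\infty(\Hb)^+$.
\end{defn}

For a closed subgroup $H$ of a group $G$, the doubly positive functionals are the non-negative functions $\mu\in L^1(H)$ for which $\int_H\mu(s)\lm_G(s)\,ds$ is a positive operator. In general we write $\norm{x}_\mu=\mu(x^*x)^{1/2}$, so that $\norm{yx}_\mu\leq\norm{y}\norm{x}_\mu$ for $x,y\in L^\infty(\Hb)$. The next result is a version of the majorant principle underlying Wiener's theorem on functions with positive Fourier coefficients (see \cite{Sh}).

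\begin{prop}\label{p:monotone} Let $\mu$ be doubly positive.
\begin{enumerate}[label=(\roman*)]
\item If $0\leq\om_1\leq\om_2$ in $L^1(\h{\G})$, then $\norm{\F(\om_1)}_\mu\leq\norm{\F(\om_2)}_\mu$.
\item The function $\xi\mapsto\norm{\F(\om_\xi)}_\mu^{1/2}$ is a seminorm on $L^2(\G)$, bounded by $\norm{\mu}^{1/4}\norm{\xi}$.
\end{enumerate}
\end{prop}

\begin{proof} $(i)$ By Proposition \ref{p:F}, $\norm{\F(\om_j)}_\mu^2=\mu(\F((\om_j\circ\h{R})\star\om_j))$. Convolution and composition with $\h{R}$ preserve positivity, so $(\om_1\circ\h{R})\star\om_1\leq(\om_2\circ\h{R})\star\om_2$. Now apply $\mu\circ\F$.

$(ii)$ Homogeneity and the bound are clear. For $t>0$ we have $\om_{\xi+\eta}\leq(1+t)\om_\xi+(1+t^{-1})\om_\eta$. By $(i)$,
$$\norm{\F(\om_{\xi+\eta})}_\mu\leq(1+t)\norm{\F(\om_\xi)}_\mu+(1+t^{-1})\norm{\F(\om_\eta)}_\mu,$$
and the infimum of the right hand side over $t$ is $(\norm{\F(\om_\xi)}_\mu^{1/2}+\norm{\F(\om_\eta)}_\mu^{1/2})^2$.
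\end{proof}

We next produce elements of $\mc{P}$. The estimate is a form of Young's inequality $L^2\star L^2\subseteq L^\infty$ (cf. \cite{LWW}), which we obtain from Schur's test.

\begin{lem}\label{l:Young} For $z\in\mphi$, the functional $\mu_z:=(f_z\circ R)\star f_z$ is doubly positive and satisfies $\mu_z\leq\norm{\Lm(z)}^2(\vphi+\psi)$.
\end{lem}

\begin{proof} Double positivity follows from Proposition \ref{p:F} $(iii)$. Fix $y\geq0$ with $\vphi(y)+\psi(y)<\infty$, and set
$$B(z_1,z_2):=((f_{z_1}\circ R)\ten f_{z_2})\Gam(y)\geq0, \ \ \ z_1,z_2\in\mphi.$$
By (\ref{e:fz}) we have $f_{z_2}\leq\norm{z_2}\vphi$ and $f_{z_1}\circ R\leq\norm{z_1}\psi$. Invariance of the Haar weights then gives
$$B(z_1,z_2)\leq\norm{z_2}\vphi(z_1)\vphi(y), \ \ \ \ B(z_1,z_2)\leq\norm{z_1}\vphi(z_2)\psi(y).$$
Suppose that $z=\sum_jt_jp_j$ is a finite sum, with $t_j>0$ and mutually orthogonal projections $p_j\in\mphi$, and let $p=\sum_jp_j$. Since $2t_jt_k\leq t_j^2+t_k^2$,
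$$2B(z,z)\leq B(z^2,p)+B(p,z^2)\leq\vphi(z^2)(\vphi(y)+\psi(y)).$$
A general $z\in\mphi$ is the limit of an increasing sequence $(z_n)$ of non-negative simple functions of $z$, each of which has the above form. As $z_n^2\leq z^2$ and $\norm{f_z-f_{z_n}}=\vphi(z-z_n)\rightarrow0$, the inequality passes to the limit.
\end{proof}

Without amenability, one cannot expect to approximate a Haar weight by elements of $\mc{P}$. Nevertheless, a uniform bound over $\mc{P}$ yields integrability, at the cost of doubling the exponent.

\begin{prop}\label{p:L2} Let $\om\in L^1(\h{\G})$ be a state such that $v:=\F(\om)$ lies in $\mc{D}(\sigma_{i/2})$ and $C:=\sup_{\mu\in\mc{P}}\norm{v}_\mu<\infty$. Then $\int g_1(t)\sigma_t(v^*v)\,dt\in\nphi$.
\end{prop}

\begin{proof} The element $y:=v^*v$ is the image under $\F$ of the state $(\om\circ\h{R})\star\om$. By Proposition \ref{p:F} $(iii)$ and Lemma \ref{l:Young},
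\begin{equation}\label{e:test}f_z(y)\leq\mu_z(y)^{1/2}\leq C\norm{\Lm(z)}, \ \ \ z\in\mphi.\end{equation}
Write $\widetilde{x}=\int g_1(t)\sigma_t(x)\,dt$, and let $z\in\mphi$ satisfy $z\leq y$. Then $\widetilde{z}\in\mphi$ and $\Lm(\widetilde{z})=K\Lm(z)$, where $K=\exp(-(\log\nabla)^2/4)$. Since $\widetilde{z}$ is self-adjoint, $J\Lm(\widetilde{z})=\nabla^{1/2}K\Lm(z)$. The inequality $e^{-s^2/4}\leq e^{1/4}e^{s/2}$, $s\in\R$, shows that $K^2\leq e^{1/4}\nabla^{1/2}K$. Using (\ref{e:fz}) and (\ref{e:test}), we find
$$e^{-1/4}\norm{\Lm(\widetilde{z})}^2\leq\la\Lm(z),\nabla^{1/2}K\Lm(z)\ra=f_{\widetilde{z}}(z)\leq f_{\widetilde{z}}(y)\leq C\norm{\Lm(\widetilde{z})}.$$
Hence $\norm{\Lm(\widetilde{z})}\leq e^{1/4}C$.

Now take a net $(e_i)$ of contractions in $\mphi$ converging strongly to $1$, and let $z_i=v^*e_iv$. Then $z_i\in\mphi$ by (W2), $z_i\leq y$, and $\widetilde{z_i}\rightarrow\widetilde{y}$ weak*. By (W1), $\widetilde{y}\in\nphi$.
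\end{proof}

\section{Domination and the Averaging Technique}

Our aim in this section is to find a state satisfying the hypotheses of Proposition \ref{p:L2} when $\A\subseteq C_0(\Hb)$. We begin with the inequality which replaces a one-sided inverse to the co-multiplication.

\begin{lem}\label{l:dom} Let $\alpha,\beta\in L^2(\G)$ be unit vectors and let $a=\hat{\lm}(\om_{\alpha,\beta})\in A(\G)$. Then $\om_{a\xi}\leq\om_\alpha\star\om_\xi$ for every $\xi\in L^2(\G)$.
\end{lem}

\begin{proof} Let $L:L^2(\G)\ten L^2(\G)\rightarrow L^2(\G)$ be the contraction $\eta\ten\zeta\mapsto\la\eta,\beta\ra\zeta$, so that $a\xi=L\h{W}(\alpha\ten\xi)$. For $x\in L^\infty(\h{\G})$,
$$\norm{xa\xi}^2=\norm{L(1\ten x)\h{W}(\alpha\ten\xi)}^2\leq\norm{(1\ten x)\h{W}(\alpha\ten\xi)}^2=(\om_\alpha\ten\om_\xi)\h{\Gam}(x^*x).$$
\end{proof}

The square integrable elements form only a left ideal, and to multiply them on the right we must control the modular groups of $\Hb$. The next two lemmas do this by means of operators on $L^2(\G)$.

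\begin{lem}\label{l:w} There is a strongly continuous unitary representation $w$ of $\R^2$ on $L^2(\G)$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item For $\xi,\eta\in L^2(\G)$ and $t\in\R$,
$$\sigma_t(\F(\om_{\xi,\eta}))=\F(\om_{w(0,t)\xi,\,w(t,t)\eta}), \ \ \ \ \sigma'_{-t}(\F(\om_{\xi,\eta}))=\F(\om_{w(t,t)\xi,\,w(0,t)\eta}).$$
\item There are automorphisms $\theta_p$ of $L^\infty(\Hb)$, $p\in\R^2$, and a constant $b\geq0$, such that
$$\theta_p(\F(\om_\xi))=\F(\om_{w(p)\xi}), \ \ \ \ (\vphi+\psi)\circ\theta_p\leq e^{b|p|}(\vphi+\psi).$$
\end{enumerate}
\end{lem}

\begin{proof} Let $\chi_t=\sigma_t\tau_{-t}$ and $\chi'_t=\sigma'_t\tau_t$. From (\ref{e:comm}) we get
$$\Gam\chi_t=(\id\ten\chi_t)\Gam, \ \ \ \ (\id\ten\chi'_t)\Gam=(\chi_t\ten\id)\Gam.$$
By the first relation and (\ref{e:bichar}), the unitary $Y=U^*(\chi_t\ten\id)(U)$ satisfies $(\Gam\ten\id)(Y)=Y_{23}$. Therefore $Y=1\ten u_t$ for a unitary $u_t\in L^\infty(\h{\G})$. Applying the second relation to the first leg of $U$ gives $U_{13}((\chi'_t\ten\id)(U))_{23}=U_{13}(1\ten1\ten u_t)U_{23}$. Thus
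\begin{equation}\label{e:u}(\chi_t\ten\id)(U)=U(1\ten u_t), \ \ \ \ (\chi'_t\ten\id)(U)=(1\ten u_t)U.\end{equation}
It follows that $(u_t)$ is a weakly, hence strongly, continuous one-parameter group. Applying $\tau_s\ten\hat{\tau}_s$ to (\ref{e:u}) and using (\ref{e:Rtau}), we see that $\hat{\tau}_s(u_t)=u_t$. Hence $w(s,t):=u_sP^{it}$ is a representation of $\R^2$.

By (\ref{e:u}) and (\ref{e:rrel}),
$$\chi_t(r(\om_{\xi,\eta}))=r(\om_{\xi,u_t\eta}), \ \ \ \chi'_{-t}(r(\om_{\xi,\eta}))=r(\om_{u_t\xi,\eta}), \ \ \ \tau_t(r(\om_{\xi,\eta}))=r(\om_{P^{it}\xi,P^{it}\eta}).$$
These automorphisms commute with $\tau_{i/4}$, so the same formulas hold with $\F$ in place of $r$. As $\sigma_t=\chi_t\tau_t$ and $\sigma'_{-t}=\chi'_{-t}\tau_t$, we obtain $(i)$. For $(ii)$, take $\theta_{(s,t)}=\chi_s\chi'_{-s}\tau_t$ and use (\ref{e:scale}).
\end{proof}

For $n\in\N$ let $\mc{P}_n=\{\mu\in\mc{P}\mid\norm{\mu}\leq n\}$, and define
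$$N_n(\xi):=\sup_{\mu\in\mc{P}_n}\norm{\F(\om_\xi)}_\mu^{1/2}, \ \ \ \xi\in L^2(\G).$$
By Proposition \ref{p:monotone}, $N_n$ is a seminorm with $N_n(\xi)\leq n^{1/4}\norm{\xi}$. We also put
$$Q:=\frac{1}{\pi}\int_{\R^2}e^{-|p|^2}w(p)\,dp\in\mc{B}(L^2(\G)).$$

\begin{lem}\label{l:Q} The operator $Q$ is positive and injective, and has the following properties.
\begin{enumerate}[label=(\roman*)]
\item There is a constant $C_1\geq1$ such that $N_n(Q\xi)\leq C_1N_n(\xi)$ for all $n\in\N$ and $\xi\in L^2(\G)$.
\item For every $k\in\nphi\cap\npsi$ there is a constant $C(k)$ such that $\norm{k\F(\om_{Q\xi})}_\mu\leq C(k)\norm{\xi}^2$ for all $\mu\in\mc{P}$ and $\xi\in L^2(\G)$.
\end{enumerate}
\end{lem}

\begin{proof} If $w(p)=\int e^{ip\cdot x}\,dE(x)$ is the spectral decomposition of $w$, then $Q=\int e^{-|x|^2/4}\,dE(x)$, which is positive and injective.

$(i)$ If $\mu\in\mc{P}_n$, then $e^{-b|p|}\mu\circ\theta_p\in\mc{P}_n$ by Lemma \ref{l:w} $(ii)$. Hence $N_n(w(p)\xi)\leq e^{b|p|/4}N_n(\xi)$. Since $N_n$ is a continuous seminorm, we may take $C_1=\pi^{-1}\int e^{-|p|^2+b|p|/4}\,dp$.

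$(ii)$ For $q\in\R^2$, the function $t\mapsto w(tq)Q$ has the entire extension
$$Q_q(z)=\frac{1}{\pi}\int_{\R^2}e^{-(p_1-zq_1)^2-(p_2-zq_2)^2}w(p)\,dp, \ \ \ \ \norm{Q_q(z)}\leq e^{|q|^2(\mathrm{Im}\,z)^2}.$$
Let $v=\F(\om_{Q\xi})$. By Lemma \ref{l:w} $(i)$, the function $t\mapsto\sigma_t(v)$ extends to the entire function
$$z\mapsto\F(\om_{Q_{(0,1)}(z)\xi,\,Q_{(1,1)}(\overline{z})\xi}),$$
and similarly for $\sigma'$. Therefore
\begin{equation}\label{e:analytic}v\in\mc{D}(\sigma_{i/2})\cap\mc{D}(\sigma'_{i/2}), \ \ \ \ \norm{\sigma_{i/2}(v)},\ \norm{\sigma'_{i/2}(v)}\leq e^{3/4}\norm{\xi}^2.\end{equation}
Applying (W2) to both Haar weights, for $\mu\in\mc{P}$ we get
$$\norm{kv}_\mu^2\leq(\vphi+\psi)(v^*k^*kv)\leq e^{3/2}(\vphi+\psi)(k^*k)\norm{\xi}^4.$$
\end{proof}

We now carry out the averaging.

\begin{prop}\label{p:average} Suppose that $\A\subseteq C_0(\Hb)$. Then there is a unit vector $\xi$ in the range of $Q$ such that $\sup_{\mu\in\mc{P}}\norm{\F(\om_\xi)}_\mu<\infty$.
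\end{prop}

\begin{proof} Choose a non-zero self-adjoint element $a\in A(\G)$. After rescaling, $a=\hat{\lm}(\om_{\alpha,\beta})$ for unit vectors $\alpha,\beta\in L^2(\G)$. The operator $X:=QaQ$ is self-adjoint, and it is non-zero because $Q$ is injective with dense range. Fix $d>0$ such that the spectral subspace $\mc{K}$ of $X$ corresponding to $\{t\in\R\mid|t|\geq d\}$ is non-zero.

By Proposition \ref{p:F} $(ii)$ and the hypothesis, $h:=\F(\om_\alpha)$ belongs to $C_0(\Hb)$. Let $\ep=d^2/(2C_1^4)$. By (\ref{e:dense}) there is $k\in\nphi\cap\npsi$ with $\norm{h-k}\leq\ep$. None of these choices depends on $n$.

Let $\eta\in L^2(\G)$ and $\mu\in\mc{P}_n$. Lemma \ref{l:dom} gives $\om_{aQ\eta}\leq\om_\alpha\star\om_{Q\eta}$. By Proposition \ref{p:monotone} $(i)$, the multiplicativity of $\F$, and Lemma \ref{l:Q} $(ii)$,
\begin{align*}
\norm{\F(\om_{aQ\eta})}_\mu&\leq\norm{h\F(\om_{Q\eta})}_\mu\\
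&\leq\norm{(h-k)\F(\om_{Q\eta})}_\mu+\norm{k\F(\om_{Q\eta})}_\mu\\
&\leq\ep N_n(Q\eta)^2+C(k)\norm{\eta}^2.
\end{align*}
Taking the supremum over $\mu\in\mc{P}_n$ and applying Lemma \ref{l:Q} $(i)$ twice,
\begin{equation}\label{e:main}N_n(X\eta)^2\leq C_1^2N_n(aQ\eta)^2\leq\ep C_1^4N_n(\eta)^2+C_1^2C(k)\norm{\eta}^2.\end{equation}

Let $m_n$ be the supremum of $N_n^2$ over the unit ball of $\mc{K}$. Each $\xi$ in this ball equals $X\eta$ for some $\eta\in\mc{K}$ with $\norm{\eta}\leq1/d$. So (\ref{e:main}) yields
$$m_n\leq\frac{\ep C_1^4}{d^2}\,m_n+\frac{C_1^2C(k)}{d^2}=\frac{m_n}{2}+\frac{C_1^2C(k)}{d^2}.$$
Since $m_n\leq n^{1/2}$ is finite, we conclude that $m_n\leq2C_1^2C(k)/d^2$ for every $n$. As $\mc{P}=\bigcup_n\mc{P}_n$, and $\mc{K}=X\mc{K}$ lies in the range of $Q$, any unit vector in $\mc{K}$ has the required properties.
\end{proof}

\begin{cor}\label{c:nonzero} If $\A\subseteq C_0(\Hb)$, then $\A\cap A(\Hb)\neq\{0\}$.\end{cor}

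\begin{proof} Let $\xi$ be as in Proposition \ref{p:average} and put $v=\F(\om_\xi)$. Then $v\neq0$ because $\om_\xi$ is a state, and $v\in\mc{D}(\sigma_{i/2})$ by (\ref{e:analytic}). Consider the non-zero positive elements
$$y_1=\int g_1(t)\sigma_t(v^*v)\,dt, \ \ \ \ y_2=\int g_1(t)\tau_t(y_1)\,dt.$$
Proposition \ref{p:L2} shows that $y_1\in\nphi$, so $y_2\in\nphi$ by (W3). On the other hand, $v^*v=\F(\om_\zeta)$ for some $\zeta\in L^2(\G)$. By Lemma \ref{l:w} $(i)$,
$$y_1=\F\bigg(\int g_1(t)\,\om_{w(0,t)\zeta,\,w(t,t)\zeta}\,dt\bigg),$$
and hence $y_2\in\A$ by Proposition \ref{p:F} $(ii)$.

For $f\in L^1(\Hb)$ put $x_f=(f\ten\id)(U^*)$. The first relation in (\ref{e:bichar}) gives
\begin{equation}\label{e:module}f\star r(\om)=r(\om(x_f\,\cdot\,)), \ \ \ \ r(\om)\star f=r(\om(\,\cdot\,x_f)), \ \ \ \om\in L^1(\h{\G}).\end{equation}
In particular, $f_z\star y_2\in\A$ for all $z\in\mphi$. By (\ref{e:fz}) and (\ref{e:W}), every $f\in L^1(\Hb)$ satisfies
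$$f(f_z\star y_2)=f_z(y_2\star f)=\la(f\ten\id)(W_{\Hb}^*)\Lm(y_2),J\Lm(z)\ra.$$
Thus $f_z\star y_2=\hat{\lm}_{\Hb}(\om_{\Lm(y_2),J\Lm(z)})\in A(\Hb)$. Since $\Lm(\mphi)$ is total in $L^2(\Hb)$, we may choose $z$ with $\la\Lm(y_2),J\Lm(z)\ra\neq0$. Then $f_z\star y_2\neq0$, by injectivity of $\hat{\lm}_{\Hb}$.
\end{proof}

\section{Closed Quantum Subgroups}

To pass from one element of $\A$ to all of them we use a zero-one law. It is a variant of the ergodicity argument in \cite[Lemma 6.4]{KV1}.

\begin{lem}\label{l:01} Let $E$ be either $C_0(\Hb)$ or $A(\Hb)$. If $\A\cap E\neq\{0\}$, then $\A\subseteq E$.\end{lem}

\begin{proof} The space $I:=r^{-1}(E)$ is a norm closed ideal of $L^1(\h{\G})$. For $E=C_0(\Hb)$ this holds because $\A\subseteq M(C_0(\Hb))$. For $E=A(\Hb)$ it follows from (\ref{e:r}), since $\hat{\lm}_{\Hb}$ is injective and $L^1(\h{\Hb})$ is a closed ideal of $C_u(\h{\Hb})^*$.

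The operators $x_f$ of (\ref{e:module}) are weak* dense in the von Neumann algebra $\mc{N}:=\rho(C_u(\h{\Hb}))''$, so $\mathrm{Ker}(r)$ is the pre-annihilator of $\mc{N}$. As $\mathrm{Ker}(r)\subseteq I$, we have $I^\perp\subseteq\mc{N}$. By (\ref{e:module}), $I^\perp$ is a weak* closed two-sided ideal of $\mc{N}$. Write $I^\perp=p\mc{N}$, where $p$ is a central projection of $\mc{N}$.

Let $\xi\in(1-p)L^2(\G)$. Then $\om_\xi\in I$, and so $\om_\alpha\star\om_\xi\in I$ for every $\alpha$. By Lemma \ref{l:dom},
$$\norm{p\hat{\lm}(\om_{\alpha,\beta})\xi}^2\leq(\om_\alpha\star\om_\xi)(p)=0$$
for all unit vectors $\alpha,\beta$. Hence $pL^\infty(\G)(1-p)=0$, and $p\in L^\infty(\G)'\cap L^\infty(\h{\G})=\C1$. If $p=1$ then $I=\mathrm{Ker}(r)$, contrary to the hypothesis. So $p=0$ and $I=L^1(\h{\G})$.
\end{proof}

\begin{thm}\label{t:proper} Let $\G$ and $\Hb$ be locally compact quantum groups. For a homomorphism from $\Hb$ to $\G$, the following conditions are equivalent:
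\begin{enumerate}[label=(\roman*)]
\item the homomorphism is proper;
\item $\A$ contains a non-zero element of $C_0(\Hb)$;
\item $\A\subseteq A(\Hb)$;
\item there is a normal unital $*$-homomorphism $\gamma:L^\infty(\h{\Hb})\rightarrow L^\infty(\h{\G})$ with $\rho=\gamma\circ\pi_{\h{\Hb}}$.
\end{enumerate}
\end{thm}

\begin{proof} $(i)\Rightarrow(ii)$: We have $\{0\}\neq\A\subseteq\pi_{\Hb}(\Pi(C_u(\G)))\subseteq C_0(\Hb)$.

$(ii)\Rightarrow(iii)$: Lemma \ref{l:01} gives $\A\subseteq C_0(\Hb)$. Then $\A\cap A(\Hb)\neq\{0\}$ by Corollary \ref{c:nonzero}, and Lemma \ref{l:01} applies again.

$(iii)\Rightarrow(iv)$: By (\ref{e:r}), the map $\om\mapsto\om\circ\rho$ is a contraction from $L^1(\h{\G})$ into $L^1(\h{\Hb})\subseteq C_u(\h{\Hb})^*$. Its adjoint $\gamma$ is normal and satisfies $\gamma\circ\pi_{\h{\Hb}}=\rho$. It restricts to a non-degenerate $*$-homomorphism on the weak* dense subalgebra $C_0(\h{\Hb})$, so it is a unital $*$-homomorphism.

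$(iv)\Rightarrow(i)$: By (\ref{e:dual}), for $\om\in L^1(\h{\G})$ we have
\begin{equation}\label{e:slices}\Pi((\id\ten\om\circ\pi_{\h{\G}})(\WW_{\G}))=(\id\ten(\om\circ\gamma)\circ\pi_{\h{\Hb}})(\WW_{\Hb})\in C_u(\Hb),\end{equation}
and the slices on the left are dense in $C_u(\G)$.
\end{proof}

We can now prove the main result. The implication $(iv)\Rightarrow(i)$ is \cite[Theorem 3.5]{DKSS}, and the equivalence of $(iii)$ and $(iv)$ also goes back to that paper. We include their short proofs.

\begin{thm}\label{t:closed} Let $\G$ and $\Hb$ be locally compact quantum groups. For a homomorphism from $\Hb$ to $\G$, the following conditions are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $\Hb$ is a closed quantum subgroup of $\G$ in the sense of Woronowicz;
\item $\A$ is weak* dense in $L^\infty(\Hb)$ and contains a non-zero element of $C_0(\Hb)$;
\item $\A=A(\Hb)$;
\item $\Hb$ is a closed quantum subgroup of $\G$ in the sense of Vaes.
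\end{enumerate}
In this case, restriction is a complete quotient map from $L^1(\h{\G})$ onto $L^1(\h{\Hb})$.
\end{thm}

\begin{proof} Under $(i)$ or $(iii)$, $\A$ is a norm dense subspace of $C_0(\Hb)$, so each of them implies $(ii)$.

$(ii)\Rightarrow(iv)$: Let $\gamma$ be given by Theorem \ref{t:proper}. Its kernel is $(1-q)L^\infty(\h{\Hb})$ for a non-zero central projection $q$. Since $\gamma$ intertwines the co-multiplications, $\gamma\ten\gamma$ annihilates $\h{\Gam}_{\Hb}(1-q)$. This means that $\h{\Gam}_{\Hb}(1-q)(q\ten q)=0$, or equivalently,
$$(1\ten(1-q))\h{W}_{\Hb}(q\ten q)=0.$$
Apply $\gamma$ to the first leg and slice by $\om\in L^1(\h{\G})$. As $\gamma(q)=1$ and $((\om\circ\gamma)\ten\id)(\h{W}_{\Hb})=r(\om)$, we obtain $(1-q)r(\om)q=0$. By the weak* density of $\A$, it follows that $(1-q)L^\infty(\Hb)q=0$. Hence $q\in L^\infty(\Hb)'\cap L^\infty(\h{\Hb})=\C1$, so $q=1$ and $\gamma$ is injective.

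$(iv)\Rightarrow(i),(iii)$: The map $\gamma$ is a normal complete isometry, so its pre-adjoint $\om\mapsto\om\circ\gamma$ is a complete quotient map onto $L^1(\h{\Hb})$. This gives $(iii)$ and the final assertion. By (\ref{e:slices}), $\Pi(C_u(\G))$ is then a dense $C^*$-subalgebra of $C_u(\Hb)$, which gives $(i)$.
\end{proof}

Results proved under the definition of Vaes, including the induction and imprimitivity theory of \cite{V}, therefore apply whenever $\Pi$ maps $C_u(\G)$ onto $C_u(\Hb)$. We record three instances.

\begin{cor} Let $\Hb$ be a closed quantum subgroup of $\G$ in the sense of Woronowicz.
\begin{enumerate}[label=(\roman*)]
\item If $\G$ is amenable, then so is $\Hb$.
\item If $\G$ is inner amenable in the sense of \cite{C}, then so is $\Hb$.
\item The translation action of $\Hb$ on $L^\infty(\G)$ is integrable.
\end{enumerate}
\end{cor}

\begin{proof} For closed quantum subgroups in the sense of Vaes, these statements are proved in \cite{Cher}, \cite[\S3]{C} and \cite{KKS}, respectively. Apply Theorem \ref{t:closed}.\end{proof}

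\begin{examples} In the classical cases the theorems take the following form.
\begin{enumerate}[label=(\roman*)]
\item For a closed subgroup $H$ of a locally compact group $G$, Theorem \ref{t:closed} is Herz's theorem. Here $Q=1$, and the space $\mc{K}$ of Proposition \ref{p:average} consists of the $L^2$-functions carried by the compact set $\{s\in G\mid|a(s)|\geq d\}$. In general, $\mc{K}$ is our substitute for compact support.
\item Let $\theta:G_1\rightarrow G_2$ be a continuous homomorphism of locally compact groups, and consider the dual homomorphism from $\Hb=\h{G_2}$ to $\G=\h{G_1}$. Then $\A$ consists of the operators $\int_{G_1}f(s)\lm_{G_2}(\theta(s))\,ds$ with $f\in L^1(G_1)$. If one of these is a non-zero element of $C^*_\lm(G_2)$, Theorem \ref{t:proper} shows that $\theta$ pushes $L^1(G_1)$ forward into $L^1(G_2)$. The image of every compact neighbourhood of the identity then has positive Haar measure, and $\theta$ is open by Steinhaus' theorem.
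\end{enumerate}
\end{examples}

\end{document}
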